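# Higher L²-homology of locally indicable groups, nonpositive immersions, and the Parafree Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a countable locally indicable group of finite rational cohomological dimension, or a finitely generated residually torsion-free nilpotent group. We prove that the $L^2$-homology of $G$ in degrees $\ge2$, and its rational cohomology in degrees $\ge3$, come from its maximal subgroups with $b_1^{(2)}=0$. These subgroups are finitely generated if $G$ is. We deduce that fundamental groups of 2-complexes with nonpositive immersions have $b_2^{(2)}=0$, as conjectured by Gromov and Wise. We also prove Baumslag's Parafree Conjecture.

## 1. Introduction

Dicks and Linnell [DL] and Antolín, Dicks and Linnell [ADL] proved that one-relator groups and surface-plus-one-relation groups have $b_k^{(2)}=0$ for $k\ge2$. Their proofs combine local indicability with special features of the presentations. We address the general question behind these results: where does the higher $L^2$-homology of a locally indicable group come from?

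Call a group *rigid* if it is nontrivial and its first $L^2$-Betti number is zero. In a countable torsion-free group, every rigid subgroup lies in a unique maximal one, which is malnormal (Peterson–Thom [PT]).

Call $G$ *admissible* if it satisfies at least one of the following conditions:

* $G$ is countable and locally indicable, and $\operatorname{cd}_{\mathbb Q}G<\infty$;
* $G$ is finitely generated and residually torsion-free nilpotent.

Groups of the second kind are also locally indicable.

**Theorem A.** *Let $G$ be admissible, and let $\mathcal P$ be a set of representatives for the conjugacy classes of its maximal rigid subgroups.*

1. *For every $k\ge2$, $\;b_k^{(2)}(G)=\sum_{P\in\mathcal P}b_k^{(2)}(P)$.*
2. *For every $\mathbb QG$-module $X$, the restriction $H^k(G;X)\to\prod_{P\in\mathcal P}H^k(P;X)$ is bijective for $k\ge3$ and surjective for $k=2$.*
3. *If $G$ is finitely generated, so is every $P\in\mathcal P$. If $G$ is of type $FP_2(\mathbb Q)$, all but finitely many $P\in\mathcal P$ are cyclic.*

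### Nonpositive immersions

A 2-complex has *nonpositive immersions* if every compact connected complex $Y$ immersed in it has $\chi(Y)\le0$ or $\pi_1Y=1$. A conjecture that Wise attributes to Gromov says that the fundamental groups of these complexes are exactly the groups of geometric dimension at most two with $b_2^{(2)}=0$; see [FLS, Conjecture 1.1]. We prove the vanishing direction in full.

**Theorem B.** *If $G$ is the fundamental group of a 2-complex with nonpositive immersions, then $b_2^{(2)}(G)=0$. Moreover, the group algebra of $G$ over any field of characteristic zero is coherent.*

Jaikin-Zapirain and Linton [JLi] proved this for finite reducible complexes without proper powers. In general they obtained the inequality $b_2^{(2)}(H)\le b_1^{(2)}(H)$ for finitely generated $H\le G$. The virtually RFRS case follows from their work and that of Fisher, Linton and Sánchez-Peralta [FLS].

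### Parafree groups

A group is *parafree* if it is residually nilpotent and has the same lower central quotients as a free group [B]. Baumslag's Parafree Conjecture says that $H_2(G;\mathbb Z)=0$ for every finitely generated parafree group $G$. Its strong form adds that $\operatorname{cd}G\le2$.

**Theorem C.** *Every finitely generated parafree group $G$ satisfies $H_2(G;\mathbb Z)=0$ and $\operatorname{cd}G\le2$. It is virtually free-by-cyclic, and hence finitely presented and coherent.*

Previously, Bridson and Reid [BR] computed $b_1^{(2)}(G)$. It was shown in [FLS] that, assuming $\operatorname{cd}G\le2$, the conjecture for $G$ is equivalent to the coherence of $G$.

### Further consequences

Let $D$ be the Linnell division ring of $G$ (see §2), and write $I_H$ for the augmentation ideal of $H$. A subgroup $H\le G$ is *$L^2$-independent* if $D\otimes_HI_H\to D\otimes_GI_G$ is injective, and *$L^2$-dense* if this map is surjective.

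**Theorem D.** *Let $G$ be admissible and finitely generated. Every subgroup $H\le G$ is $L^2$-dense in a finitely generated $L^2$-independent subgroup of $G$. In particular, suppose that $H$ is finitely generated and that $b_1^{(2)}(H)\le b_1^{(2)}(H')$ for all finitely generated $H'$ with $H\le H'\le G$. Then $H$ is $L^2$-independent.*

This was known for free groups [J] and for torsion-free virtually free-by-cyclic groups [JKS]. For admissible groups it answers Problem 2 of [JKS]. By [JKS, Theorem 1.3], it also answers their Problem 1, on the Thurston norm and splitting complexity, for these groups.

**Corollary E.** *If $G$ is admissible of type $FP_2(\mathbb Q)$ and $H^1(G;\mathbb QG)=H^2(G;\mathbb QG)=0$, then $b_1^{(2)}(G)=0$.*

For aspherical Poincaré complexes of dimension four, this vanishing was recently obtained without any indicability hypothesis [O]. We claim no novelty in that case.

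### Outline

In §3 we show that $D\otimes D$, with the diagonal action, is a projective module. In §4 we use a coalgebra attached to an affine action to transfer this projectivity to the reduced permutation module of the action. That step needs an a priori finite bound on projective dimension, which §5 supplies for residually torsion-free nilpotent groups. The theorems follow in §§6–8.

We do not prove the converse of Theorem B, nor Wise's conjecture that the groups in Theorem B are coherent.

## 2. Conventions and quoted results

Until the end of §6, $G$ is a nontrivial countable locally indicable group and $K=\overline{\mathbb Q}$. Modules are left $KG$-modules unless stated otherwise. An unadorned $\otimes$ is taken over $K$ and carries the diagonal action. We write $\operatorname{pd}$ for projective dimension, and use three standard facts.

**(M1)** If $X$ is projective, so is $X\otimes Q$. Hence $\operatorname{pd}(X\otimes Q)\le\operatorname{pd}X$ for all $X,Q$. Also $X\otimes\operatorname{Ind}_H^GQ\cong\operatorname{Ind}_H^G(X\otimes Q)$.

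**(M2)** If $X'\le X$, then $\operatorname{pd}X'\le\max\{\operatorname{pd}X,\ \operatorname{pd}(X/X')-1\}$.

**(M3)** Suppose $G$ acts cellularly on a contractible $n$-complex, and $\operatorname{pd}_{KH}X\le k$ for every cell stabilizer $H$. Then $\operatorname{pd}X\le n+k$.

We also use two theorems on division rings.

**(D1) (Jaikin-Zapirain–López-Álvarez [JLo].)** The division closure $D$ of $KG$ in the algebra of affiliated operators is a division ring. For $H\le G$,
$$b_k^{(2)}(H)=\dim_D\operatorname{Tor}_k^{KH}(D,K).$$
Let $D_H$ be the division subring generated by $KH$. Then $D$ is *Hughes-free*: if $H$ is finitely generated, $\phi:H\to\mathbb Z$ has kernel $N$, and $\phi(t)=1$, then the sum $S=\sum_jD_Nt^j$ is direct.

In this situation $S$ is a skew Laurent polynomial ring and $D_H$ is its Ore division ring of fractions. Each $u\in D_H$ therefore has an *ascending* expansion $\sum_{j\ge j_0}u_j$ and a *descending* expansion $\sum_{j\le j_0}u_j$, with terms $u_j\in D_Nt^j$. Elements of $D_Nt^j$ are called *homogeneous of degree $j$*.

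By Hughes's uniqueness theorem [H], inversion in $G$ extends to a $K$-linear anti-automorphism of $D$. Consequently
$$\operatorname{Tor}_k^{KG}(D,X)\cong H_k(G;D\otimes X).\tag{2.1}$$

Fix a Conradian left order on $G$; such an order exists because $G$ is locally indicable. Let $G$ act on the space $K^G$ of all functions by $(ga)(x)=a(g^{-1}x)$. Identify $KG$ with the finitely supported functions, so that $1\in KG$ is $\delta_1$. Let $V$ consist of the functions with well-ordered support. Let $V'$ be the corresponding space for the reverse order, which is also Conradian.

**(D2) (Gräter [G, Theorem 8.1 and Corollary 8.3].)** For any Conradian order, the actions of $KG$ on $V$ and $V'$ extend to left $D$-module structures.

Both $V$ and $V'$ are closed under pointwise multiplication by arbitrary functions. The pointwise product of an element of $V$ and an element of $V'$ has finite support.

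## 3. The module $D\otimes D$ is projective

**Theorem 3.1.** *The $KG$-module $D\otimes D$ is projective.*

The proof is an induction on a variant of the complexity used in [H, DHS, JLo].

### 3.1. Complexity

In this section, sums and products of ordinals are the natural (Hessenberg) ones. They are commutative and distributive. They are strictly increasing in each argument, provided in the case of products that the other factor is nonzero. The ordinals below $\omega^{\omega^\alpha}$ are closed under both operations.

We define *expressions* recursively. Each expression $e$ has a nonzero value $|e|\in D$, an ordinal rank $\operatorname{rk}e$, and a finite set of labels in $G$.

* A scalar in $K^\times$ is an expression of rank $1$ with no labels.
* If $g\in G$ and $|e|+|e'|g\ne0$, then $e+e'g$ is an expression of rank $\operatorname{rk}e+\operatorname{rk}e'$. Its labels are $g$ and those of $e$ and $e'$.
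* The product $ee'$ has rank $\operatorname{rk}e\cdot\operatorname{rk}e'$ and the labels of $e$ and $e'$.
* The inverse $e^{-1}$ has rank $\omega^{\omega^{\operatorname{rk}e}}$ and the labels of $e$.

Conjugating all labels by $g$ conjugates the value by $g$ and preserves the rank. We have the identities
$$ug+vh=(u+vhg^{-1})g,\qquad ug\,vh=u(gvg^{-1})gh,\qquad (ug)^{-1}=(g^{-1}ug)^{-1}g^{-1}.$$
They show that the elements $|e|g$, together with $0$, form a division ring containing $KG$. This division ring is therefore $D$.

Put $\tau(0)=0$. For $u\ne0$, let $\tau(u)$ be the least rank of an expression $e$ with $u\in|e|G$. Then $\tau$ is unchanged under multiplication on either side by elements of $K^\times G$, and the same identities give
$$\tau(u+v)\le\tau(u)+\tau(v),\qquad\tau(uv)\le\tau(u)\tau(v),\qquad\tau(u^{-1})\le\omega^{\omega^{\tau(u)}}.\tag{3.1}$$
Call $e$ *optimal* if $\operatorname{rk}e=\tau(|e|)$. By (3.1) and strict monotonicity, subexpressions of optimal expressions are optimal.

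**Lemma 3.2.** *Let $H,\phi,N$ be as in (D1). Let $e$ be an expression with labels in $H$, and let $\sum u_j$ be either expansion of $u=|e|$.*

*(a) For every finite $J\subset\mathbb Z$, $\;\sum_{j\in J}\tau(u_j)\le\operatorname{rk}e$. In particular, if $u$ is not homogeneous, then $\tau(u_j)<\operatorname{rk}e$ for all $j$.*

*(b) If $e$ is optimal and $u$ is homogeneous, then all labels of $e$ lie in $N$. In particular, $u$ has degree $0$.*

*Proof.* Both parts are proved by induction on the construction of $e$, and both are clear for scalars.

(a) For sums and products, use (3.1) and distributivity. Let $e=f^{-1}$. If $|f|$ is homogeneous, then so is $u$, and the claim is clear.

Otherwise, every term $w_k$ in the expansion of $|f|$ has $\tau(w_k)<\operatorname{rk}f\le\operatorname{rk}e$. The leading term $w$ thus satisfies $\tau(w^{-1})<\operatorname{rk}e$. Each $u_j$ is a finite sum of products of the elements $\pm w^{-1}$ and $w_k$. The claim follows because the ordinals below $\operatorname{rk}e$ are closed under sums and products.

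(b) Let $u$ have degree $j$.

Suppose $e=e'+e''g$, and put $u'=|e'|$ and $u''=|e''|g$. Then $u=u'_j+u''_j$. If $u'$ or $u''$ had a nonzero term of another degree, (a) would give $\tau(u)<\operatorname{rk}e$. So both are homogeneous of degree $j$. By induction the labels of $e'$ and $e''$ lie in $N$. Hence $j=0$ and $\phi(g)=0$.

Suppose $e=e'e''$, with factors of values $u'$ and $u''$. Then $u=\sum_{k+l=j}u'_ku''_l$. If a factor were not homogeneous, this sum would omit some nonzero product $u'_ku''_l$, and (a) would again give $\tau(u)<\operatorname{rk}e$. So induction applies to both factors.

Finally, if $e=f^{-1}$, then $|f|$ is homogeneous and induction applies to $f$. ∎

### 3.2. Detecting tensors

For $a\in V$ and $b\in V'$, pointwise multiplication gives a $KG$-linear map
$$\theta_{a,b}:D\otimes D\to KG,\qquad u\otimes v\mapsto(ua)\cdot(vb).$$

**Proposition 3.3.** *For every right $KG$-module $Q$, the maps*
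$$1\otimes\theta_{a,b}:\ Q\otimes_{KG}(D\otimes D)\to Q\qquad(a\in V,\ b\in V')$$
*have zero common kernel.*

*Proof.* Let $\mathcal N$ be the common kernel. For $p,p'\in D$, right multiplication by $p\otimes p'$ acts on $Q\otimes_{KG}(D\otimes D)$. It is invertible when $p,p'\ne0$. It preserves $\mathcal N$, since composing it with $\theta_{a,b}$ gives $\theta_{pa,p'b}$.

Suppose $\mathcal N\ne0$. Choose a nonzero $y\in\mathcal N$ and a representation
$$y=\sum_{i=1}^rq_i\otimes u_i\otimes v_i\qquad(u_i,v_i\ne0)$$
for which the *weight* $\sum_i\omega^{\tau(u_i)+\tau(v_i)}$ is as small as possible.

After moving group elements across $\otimes_{KG}$, we may assume that $u_i=|e_i|$ and $v_i=|e_i'|g_i$, with $e_i,e_i'$ optimal and $g_i\in G$. After multiplying $y$ by $1\otimes g_1^{-1}$, we may also assume that $g_1=1$. Neither operation changes the weight.

Let $H$ be generated by the $g_i$ and all labels of the $e_i$ and $e_i'$. If $H=1$, then $y=q\otimes1\otimes1$ for some $q$. Applying $\theta_{\delta_1,\delta_1}$ gives $q=0$, a contradiction. So there is an epimorphism $\phi:H\to\mathbb Z$. Let $N,t,S$ be as in (D1).

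Take the *descending* expansions $u_i=\sum_ju_{ij}$ and the *ascending* expansions $v_i=\sum_kv_{ik}$. For $d\in\mathbb Z$ put
$$y_d=\sum_i\ \sum_{k-j=d}q_i\otimes u_{ij}\otimes v_{ik}.$$
Each of these sums is finite, and $y_d=0$ for $d\ll0$.

*Step 1: every $y_d$ has a representation of smaller weight than that of $y$.*

If $u_i$ or $v_i$ is not homogeneous, then by Lemma 3.2(a) the index $i$ contributes finitely many terms with strictly smaller exponent. Their total weight is less than $\omega^{\tau(u_i)+\tau(v_i)}$. If both are homogeneous, the index $i$ contributes at most its original term.

It remains to treat the case in which all $u_i$ and $v_i$ are homogeneous. By Lemma 3.2(b), all labels then lie in $N$, so the $i$th term occurs only in $y_{\phi(g_i)}$. Since $\phi(g_1)=0$ and $\phi\ne0$, the numbers $\phi(g_i)$ are not all equal. Hence every $y_d$ omits a term.

*Step 2: clearing denominators.*

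By the Ore condition there are nonzero $p,p'\in S$ with $u_ip,\,v_ip'\in S$ for all $i$. Write $p=\sum p_l$ and $p'=\sum p'_m$ as sums of homogeneous terms. Then $z=y(p\otimes p')$ is a finite sum $\sum_dz_d$, where
$$z_d=\sum_i\sum_{k-j=d}q_i\otimes(u_ip)_j\otimes(v_ip')_k=\sum_{l,m}y_{d+l-m}\,(p_l\otimes p'_m).\tag{3.2}$$

*Step 3: every $z_d$ lies in $\mathcal N$.*

Given $\kappa\in K^\times$, choose a function $\psi:G\to K^\times$ with $\psi(hx)=\kappa^{\phi(h)}\psi(x)$ for all $h\in H$ and $x\in G$. Pointwise multiplication by $\psi$, on $V$ or on $V'$, commutes with $KN$. It therefore commutes with $D_N$. So for $u$ homogeneous of degree $j$ and $v$ homogeneous of degree $k$,
$$u(\psi a)=\kappa^{-j}\,\psi\cdot(ua),\qquad v(b/\psi)=\kappa^k\,(vb)/\psi.$$
Since $z\in\mathcal N$, we obtain
$$0=(1\otimes\theta_{\psi a,\,b/\psi})(z)=\sum_d\kappa^d\,(1\otimes\theta_{a,b})(z_d).$$
This holds for infinitely many $\kappa$, so each coefficient vanishes.

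*Step 4: conclusion.*

In (3.2), the term with $l$ largest and $m$ smallest is the unique one with the largest index $d+l-m$. Its multiplier $p_l\otimes p'_m$ is invertible. Induction on $d$, using Step 3, therefore shows that every $y_d$ lies in $\mathcal N$.

By Step 1 and minimality, every $y_d$ is zero. Then $z=0$ by (3.2), and so $y=0$, a contradiction. ∎

*Proof of Theorem 3.1.* This is now the standard argument that countably generated locally projective modules are projective. Write $X=D\otimes D$.

For $w\in X$, let $J$ be the right ideal generated by all $\theta_{a,b}(w)$. Proposition 3.3 with $Q=KG/J$ shows that $w\in JX$. Thus $w=\sum_i\theta_{a_i,b_i}(w)w_i$ for finitely many $w_i\in X$. In other words, $w$ is fixed by an endomorphism of $X$ that factors through a finitely generated free module.

The set $X$ is countable, so enumerate it as $x_1,x_2,\dots$. Put $U_0=1$. Inductively choose an endomorphism $T_n=\beta_n\alpha_n$ that factors through a free module $F_n$ and fixes $U_{n-1}x_n$, and put $U_n=(1-T_n)U_{n-1}$.

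Then $U_n$ kills $x_1,\dots,x_n$. So $x\mapsto(\alpha_nU_{n-1}x)_n$ maps $X$ into $\bigoplus F_n$. Since $T_nU_{n-1}=U_{n-1}-U_n$, this map has left inverse $\sum\beta_n$. ∎

## 4. Affine actions

Let $W$ be a left $D$-module, and let $c:G\to W$ be a cocycle, so $c(gh)=c(g)+gc(h)$. Let $\Lambda$ be the set $W$ with the *affine action* $g*w=gw+c(g)$. Call a subgroup *elliptic* if it fixes a point of $\Lambda$. Put
$$M=\ker(\varepsilon:K\Lambda\to K),$$
where $K\Lambda$ is the permutation module and $\varepsilon$ is the augmentation.

If $g\ne1$, then $g-1$ is invertible in $D$, so $g$ fixes exactly one point. Thus a subgroup $P$ fixing $\lambda$ acts freely on $\Lambda\setminus\{\lambda\}$. As a $KP$-module, $M\cong K[\Lambda\setminus\{\lambda\}]$. Hence:
$$M\text{ is free over }KP\text{ for every elliptic subgroup }P.\tag{4.1}$$

**Theorem 4.1.** *Suppose $\operatorname{pd}M<\infty$. Then $D\otimes M$ and $M\otimes M$ are projective, and $\operatorname{pd}M\le1$.*

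### 4.1. An algebra of functions

Let $C=D\otimes_{KG}M$. Pushing $K\Lambda$ out along $M\to C$ gives a $KG$-module $E$, a map $\iota:K\Lambda\to E$, and an exact sequence
$$0\to C\to E\xrightarrow{\ \varepsilon\ }K\to0.$$

A function $f:\Lambda\to K$ determines a $KG$-linear map $f^\flat:K\Lambda\to K^G$ by $f^\flat(\lambda)(x)=f(x^{-1}*\lambda)$. Define
$$\mathcal A=\{f:\Lambda\to K\ \mid\ f^\flat(M)\subseteq V\}.$$
This is an analogue of the algebra of almost invariant sets in the theory of ends, with well-ordered sets in place of finite ones.

The space $\mathcal A$ is a unital algebra under pointwise multiplication. Indeed, the support of $(ff')^\flat(\lambda-\mu)$ lies in the union of the supports of $f^\flat(\lambda-\mu)$ and $f'^\flat(\lambda-\mu)$.

For $f\in\mathcal A$, the map $f^\flat:M\to V$ extends $D$-linearly to $C$. Hence $f^\flat$ extends to a $KG$-linear map $E\to K^G$. We regard $f$ as a linear functional on $E$ by setting $f(m)=f^\flat(m)(1)$. The constant function $1$ gives $\varepsilon$.

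**Lemma 4.2.**

*(a) The functionals in $\mathcal A$ separate the elements of $E$.*

*(b) If $\xi\in E$ and $\varepsilon(\xi)=1$, then the stabilizer of $\xi$ is elliptic.*

*(c) The map $\iota$ is injective. In particular, $M\subseteq C$.*

*Proof.* (a) Elements outside $C$ are detected by $\varepsilon$. If $0\ne m\in C$, choose a $D$-linear map $\beta:C\to V$ with $\beta(m)=\delta_1$. Extend the functional $m'\mapsto\beta(1\otimes m')(1)$ from $M$ to $K\Lambda$. This gives $f\in\mathcal A$ with $f^\flat|_C=\beta$, so $f(m)=1$.

(b) Let $G$ act on $W\oplus K$ by $g(w,\kappa)=(gw+\kappa c(g),\kappa)$. The $KG$-linear map $K\Lambda\to W\oplus K$ given by $\lambda\mapsto(\lambda,1)$ sends $M$ into the $D$-module $W$. It therefore extends to $E$. The extension sends $\xi$ to some $(\lambda,1)$, and the stabilizer of $\xi$ fixes $\lambda$.

(c) The map in (b) shows that $\iota$ is injective on the set $\Lambda$. By (a), distinct points of $\Lambda$ then define distinct algebra homomorphisms $\mathcal A\to K$. Such homomorphisms are linearly independent. ∎

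From now on we regard $K\Lambda$ as a submodule of $E$. Put $Y=\ker(\varepsilon\otimes\varepsilon:E\otimes E\to K)$. The map $\varepsilon\otimes1$ gives an exact sequence
$$0\to C\otimes E\to Y\to C\to0.\tag{4.2}$$

**Lemma 4.3.** *There are a $D$-module $B$ containing $Y$ as a $KG$-submodule, and submodules $E_2\le E_1\le E$, with the following properties, where $Z=B/Y$.*

*(a) $E/E_1$ embeds in $Z$, and $E_1/E_2$ embeds in $Z\otimes E$.*

*(b) $E_2$ is a direct sum of modules induced from elliptic subgroups.*

*Proof.* Let $\Pi=\prod K^G$ and $B=\prod V\subseteq\Pi$, with both products indexed by the pairs $(f,f')\in\mathcal A^2$. The formula
$$m\otimes m'\mapsto\big(f^\flat(m)\cdot f'^\flat(m')\big)_{f,f'}$$
defines a $KG$-linear map $E\otimes E\to\Pi$. It is injective by Lemma 4.2(a), and we treat it as an inclusion.

Since $Y=C\otimes E+E\otimes C$, we have $Y\subseteq B$. The coordinate $f=f'=1$ of a tensor is the constant function given by $\varepsilon\otimes\varepsilon$. No nonzero constant lies in $V$, because $G$ has no least element. Hence $B\cap(E\otimes E)=Y$.

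Define a $KG$-linear map
$$\Delta:E\to\Pi,\qquad\Delta m=\big((ff')^\flat(m)\big)_{f,f'}.$$
Then $\Delta C\subseteq B$, and $\Delta\lambda=\lambda\otimes\lambda$ for $\lambda\in\Lambda$. So $\Delta E\subseteq B+E\otimes E$. Put
$$E_1=\Delta^{-1}(E\otimes E),\qquad E_2=\Delta^{-1}(E_1\otimes E).$$
The map $\Delta$ embeds $E/E_1$ in $(B+E\otimes E)/(E\otimes E)\cong Z$. It also embeds $E_1/E_2$ in $(E/E_1)\otimes E$. This proves (a).

For (b), we first show that $\Delta E_2\subseteq E_2\otimes E_2$. Evaluating coordinates at $1\in G$ gives
$$(f\otimes f')(\Delta m)=(ff')(m)\qquad(m\in E_1,\ f,f'\in\mathcal A).\tag{4.3}$$
In particular, $\Delta m$ is a symmetric tensor.

Let $m\in E_2$, and put $T=\{(\mathrm{id}\otimes f)\Delta m:f\in\mathcal A\}$. This is a finite-dimensional subspace of $E_1$. By Lemma 4.2(a) and symmetry, $\Delta m\in T\otimes T$.

Take $s=(\mathrm{id}\otimes f'')\Delta m\in T$. Repeated use of (4.3) gives
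$$(f\otimes f')(\Delta s)=(ff')(s)=(ff'f'')(m)=(f\otimes f'f'')(\Delta m).$$
Thus $(\mathrm{id}\otimes f')\Delta s=(\mathrm{id}\otimes f'f'')\Delta m\in T$ for all $f'$. By symmetry, $\Delta s\in T\otimes T$. Therefore $T\subseteq E_2$, as required.

By (4.3) and Lemma 4.2(a), $(E_2,\Delta,\varepsilon)$ is a coassociative, cocommutative, counital coalgebra. The group $G$ acts on it by automorphisms.

Over an algebraically closed field, such a coalgebra is the direct sum of its irreducible components, and each component contains exactly one group-like element [Sw, §8.0]. The group $G$ permutes the components. The stabilizer of a component fixes its group-like element $\xi$, and $\varepsilon(\xi)=1$. Lemma 4.2(b) now gives (b). ∎

### 4.2. Transfer of projectivity

**Proposition 4.4.** *Suppose $\operatorname{pd}M<\infty$. If $L$ is a $KG$-module and $L\otimes D$ is projective, then $L\otimes M$ is projective.*

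*Proof.* Every $D$-module is a direct sum of copies of $D$, so $L\otimes C$ and $L\otimes B$ are projective. By (4.2) and (M1), so is $L\otimes Y$. Hence $\operatorname{pd}(L\otimes Z)\le1$.

By Lemma 4.2(c) there is an exact sequence
$$0\to L\otimes M\otimes Z\to L\otimes C\otimes Z\to L\otimes(C/M)\otimes Z\to0.$$
By (M1), the middle term is projective and the last term has projective dimension at most $1$. So $L\otimes M\otimes Z$ is projective, by (M2).

Put $X=L\otimes M$ and $d=\operatorname{pd}X$, which is finite by (M1). Suppose that $d\ge1$. Call a module $Q$ *good* if $\operatorname{pd}(X\otimes Q)<d$.

Good modules are closed under extensions. They are also closed under submodules. This follows from (M2), since $\operatorname{pd}(X\otimes Q')\le d$ for every module $Q'$.

We have just shown that $Z$ is good, and hence so is $Z\otimes E$. By Lemma 4.3(b), (4.1) and (M1), the module $M\otimes E_2$ is projective, so $E_2$ is good. Lemma 4.3(a) now shows that $E$ is good.

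To reach a contradiction, we show that $X$ is a direct summand of $X\otimes E$. Since $L\otimes C$ is projective, the surjection
$$1\otimes\varepsilon\otimes1:\ L\otimes K\Lambda\otimes C\to L\otimes C$$
has a $KG$-linear section $\sigma$. Recall that $\Delta\lambda=\lambda\otimes\lambda$, and define
$$s:L\otimes M\to L\otimes K\Lambda\otimes E,\qquad s(l\otimes m)=l\otimes\Delta m-\sigma(l\otimes m).$$
Then $(1\otimes\varepsilon\otimes1)s=0$, so $s$ takes values in $L\otimes M\otimes E$. Also $(1\otimes1\otimes\varepsilon)s$ is the identity, because $\varepsilon(C)=0$.

Hence $d\le\operatorname{pd}(X\otimes E)<d$, a contradiction. ∎

*Proof of Theorem 4.1.* By Theorem 3.1, Proposition 4.4 applies with $L=D$. So $D\otimes M$ is projective. The proposition therefore applies with $L=M$, so $M\otimes M$ is projective. Finally, $M\otimes K\Lambda$ is projective by (4.1) and (M1). Thus
$$0\to M\otimes M\to M\otimes K\Lambda\to M\to0\tag{4.4}$$
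is a projective resolution. ∎

## 5. The dimension hypothesis

**Proposition 5.1.** *If $G$ is admissible, then $\operatorname{pd}M<\infty$ for every affine action of $G$.*

*Proof.* If $\operatorname{cd}_{\mathbb Q}G<\infty$, this follows from (M1). So let $G$ be finitely generated and residually torsion-free nilpotent.

Let $N_1\ge N_2\ge\cdots$ be the rational lower central series of $G$. Its intersection is trivial. Ordering each factor $N_m/N_{m+1}$ gives a bi-invariant order on $G$ in which every $N_m$ is convex.

For this order, $V$ is the Malcev–Neumann division ring under convolution. By (D2), we may identify $D$ with the division closure of $KG$ in $V$.

*Step 1: a filtration of $D$.* This step is in the spirit of [EL] and [Ki].

Let $R_m\subseteq V$ consist of the series whose support meets each coset of $N_m$ in a finite set. Such a support has well-ordered image in $G/N_m$. It follows that $R_m$ is a subring, and clearly $R_m\subseteq R_{m+1}$.

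Let $0\ne a\in R_m$. Write $a=\kappa g(1-b)$, where $\kappa g$ is the leading term, so that every element of $\operatorname{supp}b$ is greater than $1$. If $b\ne0$, choose $m'\ge m$ so that the least element of $\operatorname{supp}b$ lies outside $N_{m'}$.

By convexity, $\operatorname{supp}b$ maps to a well-ordered set of strictly positive elements of $G/N_{m'}$. By Neumann's lemma, each element of $G/N_{m'}$ is a product of members of this set in only finitely many ways. Hence $\sum_{k\ge0}b^k\in R_{m'}$, and so $a^{-1}\in R_{m'}$.

Thus $\bigcup_mR_m$ is a division ring, and it contains $D$.

Since $G$ is finitely generated, $c(G)$ lies in a finite-dimensional subspace $D^r$ of $W$, and $c(G)\subseteq R_m^r$ for some $m$. Put $N=N_m$.

*Step 2: every finitely generated one-ended subgroup $H\le N$ is elliptic.*

For each coset $Ng$, restricting supports to $Ng$ gives a cocycle $c_{Ng}:H\to K[Ng]^r$. The target is a free $KH$-module. Since $H$ is finitely generated and $H^1(H;KH)=0$, there is $w_{Ng}\in K[Ng]^r$ with
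$$c_{Ng}(h)=(1-h)w_{Ng}\qquad(h\in H).$$

Choose $w_{Ng}=0$ whenever $c_{Ng}=0$. Each remaining coset meets the support of $c(h)$ for one of finitely many generators $h$ of $H$. These cosets therefore form a well-ordered set.

So $w=\sum w_{Ng}$ lies in $V^r$, and $c(h)=(1-h)w$ for all $h\in H$. Applying a left $D$-linear retraction $V^r\to D^r$ to $w$ gives a point fixed by $H$.

*Step 3: conclusion.*

By the theorems of Grushko and Stallings [St], every finitely generated $H\le N$ is a free product of one-ended groups and infinite cyclic groups. All these factors are elliptic. By (4.1) and (M3), $\operatorname{pd}_{KH}M\le1$.

The group $N$ is a countable ascending union of finitely generated subgroups, so it acts on a tree with finitely generated stabilizers. Hence $\operatorname{pd}_{KN}M\le2$.

Finally, $G/N$ is finitely generated, torsion-free and nilpotent, so it acts freely on a finite-dimensional contractible complex. One more application of (M3) completes the proof. ∎

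## 6. Proofs of Theorems A and D and Corollary E

Let $G$ be admissible. For $H\le G$, abbreviate $\mathcal H_k(H)=\operatorname{Tor}_k^{KH}(D,K)$.

The following observation is essentially the one used by Jaikin-Zapirain and Linton [JLi].

**Lemma 6.1.** *Let $R$ be a projective module. If a submodule $R_0$ spans a finite-dimensional subspace of $D\otimes_{KG}R$, then $R_0$ lies in a finitely generated submodule of $R$.*

*Proof.* Choose a dual basis $(r_i,\varphi_i)$ for $R$. Each $\varphi_i:R\to KG$ extends to a $D$-linear map $D\otimes_{KG}R\to D$. The span of $R_0$ is spanned by finitely many elements of $R_0$, and all but finitely many $\varphi_i$ vanish on these elements. Since $KG\subseteq D$, those $\varphi_i$ vanish on all of $R_0$. ∎

**Theorem 6.2.** *For an affine action of $G$, let $(P_i)$ be the stabilizers of a set of orbit representatives.*

*(a) The map $\bigoplus_i\mathcal H_k(P_i)\to\mathcal H_k(G)$ is bijective for $k\ge2$ and injective for $k=1$.*

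*(b) For every $KG$-module $X$, the map $H^k(G;X)\to\prod_iH^k(P_i;X)$ is bijective for $k\ge3$ and surjective for $k=2$.*

*(c) If $G$ is finitely generated, so is every $P_i$.*

*Proof.* By Proposition 5.1, Theorem 4.1 and (2.1), we have $\operatorname{pd}M\le1$ and $\operatorname{Tor}_k^{KG}(D,M)=0$ for $k\ge1$. Parts (a) and (b) follow from the long exact sequences of $0\to M\to K\Lambda\to K\to0$ and Shapiro's lemma.

For (c), let $\Lambda_0\cong G/P$ be an orbit, and put $M_0=M\cap K\Lambda_0$. This module is a quotient of $I_G$, so it is finitely generated.

Choose a surjection $F\to M$ from a free module $F=F_0\oplus F'$, where $F_0$ is finitely generated and free and maps onto $M_0$. Its kernel $R$ is projective, and $D\otimes_{KG}R\to D\otimes_{KG}F$ is injective. By Lemma 6.1, $R\cap F_0$ lies in a finitely generated submodule $R_1\le R$.

Let $F_1$ be a finitely generated free summand of $F$ containing $F_0+R_1$. The inclusion $M_0\to M$ factors through the finitely presented module $M_1=F_1/R_1$.

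Let $X_1$ be the pushout of $K\Lambda_0\leftarrow M_0\to M_1$. It is an extension of $K$ by $M_1$, so it is finitely presented. The composite
$$K\Lambda_0\to X_1\to K\Lambda\to K\Lambda_0,$$
whose last map is the projection, is the identity. Thus $K[G/P]$ is finitely presented. So the left ideal $KG\cdot I_P$ is finitely generated, and therefore $P$ is finitely generated. ∎

For every nontrivial $H\le G$ there is an exact sequence
$$0\to\mathcal H_1(H)\to D\otimes_{KH}I_H\to D\to0.\tag{6.1}$$
Cocycles $H\to W$ correspond to $D$-linear maps $D\otimes_{KH}I_H\to W$. The coboundaries correspond to the maps that vanish on $\mathcal H_1(H)$.

**Proof of Theorem A.** Use the *universal* action, given by $W=D\otimes_{KG}I_G$ and $c(g)=1\otimes(g-1)$. By the preceding remark, a nontrivial subgroup $H$ is elliptic if and only if $\mathcal H_1(H)\to\mathcal H_1(G)$ is zero.

In particular, rigid subgroups are elliptic. For a nontrivial point stabilizer $P$, the map $\mathcal H_1(P)\to\mathcal H_1(G)$ is zero, and it is injective by Theorem 6.2(a). So $P$ is rigid.

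Stabilizers of distinct points intersect trivially. It follows that the nontrivial point stabilizers are exactly the maximal rigid subgroups, and that the non-free orbits correspond bijectively to $\mathcal P$.

Theorem 6.2 now gives (1), (2) and the first assertion of (3). For (2), note that a $\mathbb QG$-module $X$ is a direct summand of $K\otimes_{\mathbb Q}X$.

Suppose that $G$ is of type $FP_2(\mathbb Q)$, so that $H^2(G;-)$ commutes with direct sums of $\mathbb QG$-modules. A noncyclic $P\in\mathcal P$ is not free, so $\operatorname{cd}_{\mathbb Q}P\ge2$ by Dunwoody's theorem [Du]. By inducing a suitable module, we obtain a $\mathbb QG$-module $X_P$ with $H^2(P;X_P)\ne0$.

By (2), some class in $H^2(G;\bigoplus_PX_P)$ has a nonzero component in every $H^2(P;X_P)$. This class has only finitely many nonzero components. So only finitely many $P\in\mathcal P$ are noncyclic. ∎

**Proof of Theorem D.** We may assume that $H\ne1$. Let $U$ be the image of $D\otimes_{KH}I_H$ in $D\otimes_{KG}I_G$. Consider the affine action on $(D\otimes_{KG}I_G)/U$ induced by the universal cocycle, and let $\bar H\ge H$ be the stabilizer of $0$.

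By Theorem 6.2 and (6.1), $\bar H$ is finitely generated and $L^2$-independent. The image of $D\otimes_{K\bar H}I_{\bar H}$ is $U$, so $H$ is $L^2$-dense in $\bar H$.

Under the additional hypothesis, $b_1^{(2)}(H)\le b_1^{(2)}(\bar H)$. By (6.1), the surjection $D\otimes_{KH}I_H\to D\otimes_{K\bar H}I_{\bar H}$ of finite-dimensional spaces is then bijective. ∎

**Proof of Corollary E.** The hypotheses imply that $H^1(G;-)$ and $H^2(G;-)$ vanish on projective $KG$-modules. For the universal action, (4.4) then gives $H^1(G;M)=0$. So $K\Lambda$ has a nonzero invariant vector, and $\Lambda$ has a finite orbit.

A nontrivial element fixes this orbit pointwise, so the orbit is a single point. Thus $G$ is a point stabilizer, and hence is rigid. ∎

## 7. Nonpositive immersions

Let $G\ne1$ be the fundamental group of a 2-complex with nonpositive immersions. We use three known facts.

* $G$ is locally indicable (Wise [W]).
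* The complex is aspherical, so $\operatorname{cd}G\le2$ ([W] and [JLi, §2.4]).
* Every finitely generated $H\le G$ satisfies $b_2^{(2)}(H)\le b_1^{(2)}(H)$ [JLi, §2.4].

**Proof of Theorem B.** Both conclusions hold for a group if they hold for all its finitely generated subgroups. So we may replace $G$ by a nontrivial finitely generated subgroup. It inherits the three facts above and is admissible.

By Theorem A(3), every $P\in\mathcal P$ is finitely generated. Hence
$$b_2^{(2)}(P)\le b_1^{(2)}(P)=0.$$
Theorem A(1) gives $b_2^{(2)}(G)=0$.

Coherence of the group algebra now follows by the method of [JLi]. For the rest of this proof let $K$ be any field of characteristic zero, and let $D$ be the Hughes-free division ring of $KG$ [JLo]. The formula for $b_2^{(2)}$ in (D1), together with (D2), (2.1) and Lemma 6.1, remains valid.

For any module $Q$, the formula
$$u\otimes q\mapsto\Big(x\mapsto(u\delta_1)(x)\,\ell(x^{-1}q)\Big)_{\ell\in\operatorname{Hom}_K(Q,K)}$$
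embeds $D\otimes Q$ in the $D$-module $\prod_\ell V$. The functor $H_2(G;-)$ is left exact, since $\operatorname{cd}G\le2$. It vanishes on $D$-modules, since $b_2^{(2)}(G)=0$. Therefore $\operatorname{Tor}_2^{KG}(D,Q)=0$ for all $Q$.

Let $I$ be a finitely generated left ideal, and take an exact sequence $0\to R\to F\to I\to0$ with $F$ finitely generated and free. The module $R$ is projective, because $KG$ has global dimension at most $2$.

The map $D\otimes_{KG}R\to D\otimes_{KG}F$ has kernel $\operatorname{Tor}_2^{KG}(D,KG/I)=0$. By Lemma 6.1, $R$ is finitely generated. So $I$ is finitely presented. ∎

## 8. The Parafree Conjecture

The following lower bound is due to Bridson and Reid [BR]. We include the short proof.

**Lemma 8.1.** *Let $H$ be a finitely generated dense subgroup of a free pro-$p$ group $\mathbf F$ of rank $r\ge1$. Then $b_1^{(2)}(H)\ge r-1$. Moreover, $H$ is RFRS.*

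*Proof.* Let $U_0=\mathbf F$, let $U_{i+1}$ be the Frattini subgroup of $U_i$, and put $H_i=H\cap U_i$. The $H_i$ form a chain of finite-index normal subgroups of $H$ with trivial intersection.

The group $U_i$ is free pro-$p$ of rank $r_i=(r-1)[H:H_i]+1$. The image of $H_i$ in $U_i^{\rm ab}\cong\mathbb Z_p^{r_i}$ is finitely generated, torsion-free and dense. So $b_1(H_i)\ge r_i$. The inequality of Lück and Osin for finitely generated residually finite groups [LO] gives
$$b_1^{(2)}(H)\ \ge\ \limsup_i\frac{b_1(H_i)}{[H:H_i]}\ \ge\ r-1.$$
Each map $H_i\to H_i/H_{i+1}$ factors through the same torsion-free abelian image. This is the RFRS condition. ∎

**Theorem 8.2.** *Let $G$ be a finitely generated abstract subgroup of a free pro-$p$ group. Then every maximal rigid subgroup of $G$ is finitely generated and abelian, and $b_k^{(2)}(G)=0$ for all $k\ge2$.*

*Proof.* The group $G$ is residually torsion-free nilpotent, so it is admissible. By Theorem A(3), a maximal rigid subgroup $P$ is finitely generated.

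The closure of $P$ is a free pro-$p$ group, and it has rank $1$ by Lemma 8.1. So $P$ is infinite abelian, and all its $L^2$-Betti numbers vanish. Now apply Theorem A(1). ∎

We need three more known results.

* Two-generator subgroups of parafree groups are free (Baumslag [B]).
* A finitely generated RFRS group with $\operatorname{cd}_{\mathbb Q}\le2$ and $b_2^{(2)}=0$ is virtually free-by-cyclic, where the free kernel may have infinite rank (Fisher [F, Theorem A]).
* Finitely generated free-by-cyclic groups are coherent and have finite classifying spaces (Feighn–Handel [FH]).

**Proof of Theorem C.** Let $G\ne1$ be finitely generated and parafree, and put $n=b_1(G)$. Then $G$ is residually $p$, and its pro-$p$ completion is free of rank $n$.

By Theorem 8.2, $b_2^{(2)}(G)=0$ and the maximal rigid subgroups of $G$ are finitely generated and abelian. By Baumslag's theorem they are cyclic. Theorem A(2) therefore gives $\operatorname{cd}_{\mathbb Q}G\le2$.

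By Lemma 8.1 and Fisher's theorem, $G$ has a free-by-cyclic subgroup $G_1$ of finite index. So $G$ is coherent and finitely presented. Since $G$ is torsion-free and $\operatorname{cd}G_1\le2$, Serre's theorem gives $\operatorname{cd}G\le2$. Consequently $G$ is of type $FP$, and $H_2(G;\mathbb Z)$ is free abelian of finite rank $b_2(G)$.

The group $G_1$ has a finite classifying space, so its ordinary and $L^2$-Euler characteristics agree. Both are multiplicative in the index; for the ordinary one see [Br, IX.6.3]. Hence they also agree for $G$. Using Lemma 8.1 once more,
$$1-n+b_2(G)=\chi(G)=-b_1^{(2)}(G)\le1-n.$$
Thus $b_2(G)=0$, and $H_2(G;\mathbb Z)=0$. ∎
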